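\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ov}{ov}
\newcommand{\bin}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\im}{\mathbf i}

\title{Tight Locality Bounds for Sampling Hamming Slices}
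\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many random bits each output bit must read in order to sample a uniform $n$-bit string of Hamming weight $k$. The answer is $\Theta(\log n)$ for every $1\le k\le n-1$, with or without adaptivity, and for every error between $1/\mathrm{poly}(n)$ and $1-n^{-0.49}$. For $k=n/2$, the previous bounds on the locality were $\Omega(\log^*n)$ and $O(\log^2n)$, due to Kane, Ostuni, and Wu (STOC 2024).

For strings whose weight is divisible by a fixed $q\ge3$, we show that the adaptive complexity is $\Theta(\log n)$ unless $q$ is a power of two, in which case it is $\Theta(\log\log n)$. We also derive lower bounds for succinct dictionaries.
\end{abstract}

\section{Introduction}\label{sec:intro}

Sampling a distribution can be much easier than recognizing its support. A uniform string of even weight, for example, is obtained by taking the parities of consecutive random bits, so that each output bit reads two input bits. Viola \cite{Vio12} began the systematic study of such samplers. One of his central examples is the \emph{Hamming slice} $\Dcal_k$, the uniform distribution over $n$-bit strings of weight $k$.

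Let $f\colon\bin^m\to\bin^n$, where $m$ is unrestricted, and let $f(\Ucal^m)$ be its output on a uniform input. We say $f$ is \emph{$d$-local} if each output bit depends on at most $d$ input bits. It is a \emph{depth-$d$ forest} if each output bit is computed by a decision tree of depth at most $d$. Every $d$-local function is a depth-$d$ forest. We measure the quality of a sampler by its \emph{overlap} with the target, $\ov(\Pcal,\Qcal)=1-\|\Pcal-\Qcal\|_{\mathsf{TV}}$.

Viola proved an $\Omega(\log n)$ locality bound for $k=\Theta(n)$ when the input is short or the error is very small, and asked whether these restrictions can be removed. Filmus, Leigh, Riazanov, and Sokolov \cite{FLRS23} proved a depth bound of $\Omega(\log(n/k)/\log\log(n/k))$, and Viola \cite{Vio23} obtained $\Omega(\log n)$ for non-dyadic densities such as $k/n=1/3$. Neither result applies to $k=n/2$.

That case was first handled by Kane, Ostuni, and Wu \cite{KOW24}. They showed that a $d$-local function has overlap at most $A(d)/\sqrt n$ with $\Dcal_{n/2}$, where $A(d)$ is a tower of exponentials of height $O(d)$. This gives a locality bound of $\Omega(\log^*n)$. They also showed that the tower is unavoidable in the graph elimination lemma behind their proof. Later work used that lemma to classify the symmetric distributions of constant locality \cite{KOW25a,KOW25b}, but to our knowledge the bound for $\Dcal_{n/2}$ has not been improved.

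In the other direction, $\Dcal_k$ can be sampled in depth $O(\log n)$ by permuting a fixed string with a switching network \cite{Vio12,Czu15}. Permutations need $n^{\Omega(1)}$ non-adaptive probes \cite{AGMRS26}, so this does not give a local sampler. The best locality known for $\Dcal_{n/2}$ was $O(\log^2n)$ \cite{KOW24}.

\subsection{Our Results}

We close both gaps. Our lower bound replaces the tower by a single exponential, covers every weight, and allows adaptivity.

\begin{theorem}\label{thm:lower}
For every depth-$d$ forest $f\colon\bin^m\to\bin^n$ and every $1\le k\le n-1$,
\[
\ov(f(\Ucal^m),\Dcal_k)\le O\bigl(2^{27d}/\sqrt n\bigr).
\]
\end{theorem}

The bound is optimal up to the constant $27$: when $k=n/2^d$, disjoint ANDs of $d$ bits achieve overlap $\Omega(2^{d/2}/\sqrt n)$. Our upper bound is non-adaptive.

\begin{theorem}\label{thm:upper}
Let $0<\eps\le1/2$. For every non-empty set of weights, the uniform distribution over $n$-bit strings with these weights can be sampled within distance $\eps$ by an $O(\log(n/\eps))$-local function.
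\end{theorem}

\begin{corollary}\label{cor:tight}
Fix constants $c,C>0$. For all $1\le k\le n-1$ and $n^{-C}\le\eps\le1-n^{-1/2+c}$, both the least locality and the least depth needed to sample $\Dcal_k$ within distance $\eps$ are $\Theta(\log n)$.
\end{corollary}

For the middle slice and small depth, we also find the leading constant. It is attained by the $2$-local sampler that outputs a uniform string whose weight has the parity of $n/2$.

\begin{theorem}\label{thm:constant}
If $n$ is even and $f$ is a forest of depth at most $\frac1{20}\log\log n$, then
\[
\ov(f(\Ucal^m),\Dcal_{n/2})\le(2+o(1))\binom n{n/2}2^{-n}.
\]
\end{theorem}

We next turn to periodic slices. For $\Lambda\subseteq\Zbb/q\Zbb$, let $\Dcal_{q,\Lambda}$ be uniform over the strings whose weight modulo $q$ lies in $\Lambda$. For a divisor $q_0$ of $q$, put
\[
\theta(q_0)=\frac{q_0}q\cdot\max_c\bigl|\{a\in\Lambda\colon a\equiv c\ (\mathrm{mod}\ q_0)\}\bigr|.
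\]

\begin{theorem}\label{thm:mod}
Let $q\ge3$, and let $\eta>0$ be the fraction of strings in the support of $\Dcal_{q,\Lambda}$. For $d\ge1$, every depth-$d$ forest $f$ satisfies
\[
\ov(f(\Ucal^m),\Dcal_{q,\Lambda})\le\theta(q_0)+\frac{3q}\eta\exp\Bigl(-\frac n{q^2G}\Bigr)
\]
for each of the following two choices:
\begin{enumerate}
\item[(i)] $q_0$ is the largest power of two dividing $q$, and $G=2^{44d}$;
\item[(ii)] $q_0=\gcd(q,2)$, and $G=2^{2^{10d+3}}$.
\end{enumerate}
\end{theorem}

This improves \cite[Theorem 5.17]{KOW24}, which has $q_0=\gcd(q,2)$ and a tower of height $18d$ in place of $G$. Part (i) also shows that Viola's ``majority modulo $p$'' distribution, for a prime $p=\Theta(\log n)$, is at distance $1/2-o(1)$ from every forest of depth $\frac1{50}\log n$, whatever the input length.

One might expect a single exponential to suffice in part (ii) as well. It does not.

\begin{theorem}\label{thm:two}
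Fix a power of two $q$ and a residue $c$. For large $n$, the distribution $\Dcal_{q,\{c\}}$ can be sampled within distance $1/n$ by a forest of depth $O(\log\log n)$, and by an $O((\log\log n)^4)$-local function.
\end{theorem}

Taking $q=4$ shows that Theorem~\ref{thm:constant} fails at depth $C\log\log n$ for a large constant $C$. Theorems~\ref{thm:upper}, \ref{thm:mod}, and~\ref{thm:two} together give the following.

\begin{corollary}
Fix $q\ge3$. The least depth needed to sample $\Dcal_{q,\{0\}}$ within distance $1/3$ is $\Theta(\log\log n)$ if $q$ is a power of two. Otherwise, both the least depth and the least locality are $\Theta(\log n)$.
\end{corollary}

\subsubsection{Data Structure Lower Bounds}

Suppose each string in a set $\mathcal H\subseteq\bin^n$ can be stored in $s$ bits so that any coordinate is recovered with $d$ adaptive bit probes. Running the query algorithm on a random memory gives a depth-$d$ forest whose overlap with the uniform distribution on $\mathcal H$ is at least $|\mathcal H|/2^s$ \cite{Vio12}. Our bounds therefore yield the following.

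\begin{corollary}\label{cor:ds}
Let $n$ be large.
\begin{enumerate}
\item Strings of weight $k$, where $1\le k\le n-1$, need $s\ge\log\binom nk+\frac12\log n-27d-O(1)$.
\item Strings of weight $n/2$ need $s\ge n-1$ when $d\le\frac1{20}\log\log n$.
\item For a fixed odd $q\ge3$, strings of weight divisible by $q$ need $s\ge n$ when $d\le\frac1{50}\log n$.
\end{enumerate}
\end{corollary}

In \cite{KOW24}, strings of weight $n/2$ are stored in $n-1$ bits with two probes, and it is asked whether fewer bits are possible with $O(1)$ probes. The second item shows that they are not.

\subsection{Future Directions}

Our lower bounds use that the input bits are unbiased. The arguments of \cite{KOW24} also tolerate biased inputs, and we do not improve their bounds in that model. When $q\ge4$ is a power of two, we locate the locality of $\Dcal_{q,\{0\}}$ only between $\Omega(\log\log n)$ and $O((\log\log n)^4)$. Finally, \cite{KOW24} asks whether strings of weight $n/2$ need $n-O(1)$ bits of storage even with $c\log n$ probes, for some constant $c>0$. This remains open, and Theorem~\ref{thm:two} shows that an overlap bound cannot prove it.

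\paragraph{Paper Organization.}
Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:lemmas} contains the lemmas shared by the lower bounds, which are proved in Section~\ref{sec:lower}. The samplers are built in Section~\ref{sec:upper}.

\section{Proof Overview}\label{sec:overview}

\paragraph{The Hamming Slice of Weight $n/2$.}
As in \cite{Vio12,Vio20,KOW24}, we fix some input bits and study the resulting pieces. Let $\tau=2^{-\Theta(d)}$. After we fix the $\tau n$ most used inputs, every input affects $2^{O(d)}$ outputs. If the weight of the output still depends on more than $\tau n$ inputs, the Littlewood--Offord inequality shows that it rarely equals $n/2$. Otherwise we fix those inputs too, and the weight becomes \emph{identically} constant.

When the weight is constant, every non-constant output is correlated with another output. A nonzero covariance is at least $4^{-d}$ in absolute value. By Bessel's inequality, no output can be correlated with many pairwise uncorrelated ones. So either many outputs are constant, or there are $n2^{-O(d)}$ disjoint correlated pairs. Either way the piece fails a test that the target passes with probability $1-\exp(-n2^{-O(d)})$. This exponent does not involve $\tau$, so for small $\tau$ it pays for a union bound over all pieces.

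We never need the independent neighborhoods of outputs that force the tower in \cite{KOW24}. The granularity of small marginals was used before in \cite{Vio12,KOW25b}. Combining read-$D$ concentration for the sampler with a union bound for the target also appears in \cite{BKMO26}.

\paragraph{Periodic Hamming Slices.}
Covariances are dyadic rationals, so they can be reduced modulo an odd number, and the same argument applies. Modulo $4$ we use the resampling argument of \cite{KOW24}, but we average over the popular inputs instead of fixing them. This limits the loss to two exponentials.

\paragraph{Upper Bounds.}
The sampler of \cite{KOW24} halves the string recursively and spends $\log n$ bits on each of $\log n$ levels. We instead sample the prefix sums lazily. A node of the recursion usually needs only $O(1)$ digits of the prefix sums at its endpoints, at the scale of its own standard deviation. It needs $r$ digits with probability about $2^{-r}$. A packing lemma then shows that such variable demands can be met with $O(1)$ fixed bits per node.

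For a power of two, we perturb small groups of outputs so that their weight is exactly uniform modulo $q$. Such groups can absorb any residue. A few other groups are perturbed in the opposite direction, so that the errors cancel up to order $\log n$.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. We write $|y|$ for Hamming weight, $\im$ for $\sqrt{-1}$, and $\|\alpha\|$ for the distance from a real $\alpha$ to the nearest integer. Congruence modulo $0$ means equality. The distribution $\Ucal_\gamma^n$ has independent bits of mean $\gamma$, and $\Ucal^n=\Ucal^n_{1/2}$. Two distributions are \emph{$\delta$-far} if their total variation distance is at least $\delta$. We have $\ov(\Pcal,\Qcal)=\sum_y\min\{\Pcal(y),\Qcal(y)\}\le\Pcal(\neg\Ecal)+\Qcal(\Ecal)$ for every event $\Ecal$.

\paragraph{Forests.}
In the lower bounds, all forests have depth at most $d$, where $d\ge1$ without loss of generality, and we put $\ell=2^d$. For a forest $g$, let $I(i)$ be the set of inputs queried anywhere in the tree of the output $g_i$. Then $|I(i)|<\ell$. The \emph{degree} of an input is the number of sets $I(i)$ containing it, and $g$ is \emph{read-$D$} if all degrees are at most $D$. Fixing inputs prunes the trees and preserves these properties. Each $g_i$, and hence the weight $|g|$, is a real polynomial of degree at most $d$.

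\begin{fact}\label{fct:gran}
We have $\E g_i\in\ell^{-1}\Zbb$ and $\Cov(g_i,g_j)\in\ell^{-2}\Zbb$. If $h\colon\bin^m\to\Zbb$ has degree at most $d$ and is not identically zero modulo $r$, then $\Pr[h\not\equiv0\ (\mathrm{mod}\ r)]\ge1/\ell$.
\end{fact}
\begin{proof}
The first part holds because $g_i$ and $g_ig_j$ have decision trees of depth $d$ and $2d$. For the second, $h$ has integer coefficients. Take a maximal monomial whose coefficient is nonzero modulo $r$. That coefficient survives every fixing of the other variables, so $h$ is nonzero modulo $r$ at one of the at most $\ell$ remaining points.
\end{proof}

\paragraph{Concentration and Anticoncentration.}

\begin{fact}[\cite{GLSS15}]\label{fct:read}
Let $Y_1,\dots,Y_s$ be Boolean functions of independent variables, where each variable affects at most $D$ of them. Then $\sum_aY_a$ exceeds its mean by $\delta s$ or more with probability at most $e^{-2\delta^2s/D}$. The same holds for the lower tail.
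\end{fact}

\begin{fact}[\cite{Erd45}]\label{fct:lo}
If $N$ of the reals $\Delta_j$ are nonzero and the $x_j$ are uniform bits, then $\sum_j\Delta_jx_j$ takes each value with probability at most $\binom N{\lfloor N/2\rfloor}2^{-N}\le(N+1)^{-1/2}$.
\end{fact}

\begin{fact}[\cite{Rin94}]\label{fct:clt}
Let $W$ be a sum of $n$ Boolean variables that have a dependency graph of maximum degree less than $\Delta$, and assume $\Var W\ge n/8$. Then the distribution function of $W$ is uniformly within $O(\Delta^2/\sqrt n)$ of that of the normal variable with the same mean and variance.
\end{fact}

\begin{fact}[Hypercontractivity; see {\cite[Chapter 9]{OD14}}]\label{fct:hyper}
Let $\rho$ be the random subcube that fixes each variable independently with probability $\beta$ to a uniform value. If $A\subseteq\bin^m$ has measure $p$, then $\E_\rho[\Pr[A\mid\rho]^2]\le p^{2/(1+\beta)}$.
\end{fact}

\section{Useful Lemmas}\label{sec:lemmas}

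Throughout this section, $\gamma\in(0,1/2]$ and $\tau\in(0,1]$ are parameters, and
\[
D=\ell/\tau,\qquad M=\tau^3n/\ell^5.
\]

\subsection{Total Variation Bounds}

\begin{definition}
A forest $g$ is \emph{detectable} if some event $\Ecal$ satisfies $\Ucal_\gamma^n(\Ecal)\le e^{-3\tau n}$ and $\Pr[g\notin\Ecal]\le e^{-\tau n/D}$.
\end{definition}

\begin{lemma}\label{lem:test}
Let $g$ be read-$D$. Suppose there are $s$ disjoint sets of outputs on each of which $g$ is $\delta$-far from $\Ucal_\gamma^n$. If $\delta^2s\ge6\tau n$, then $g$ is detectable.
\end{lemma}
\begin{proof}
For each set, choose an event on its coordinates that is more likely under $g$ than under $\Ucal_\gamma^n$ by at least $\delta$. Let $\Ecal$ say that the number of these events that occur exceeds its mean under $\Ucal_\gamma^n$ by at least $\delta s/2$. Since the sets are disjoint, Fact~\ref{fct:read} gives $\Ucal_\gamma^n(\Ecal)\le e^{-\delta^2s/2}$ and $\Pr[g\notin\Ecal]\le e^{-\delta^2s/(2D)}$.
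\end{proof}

Call an output $i$ \emph{correlated} if $\Cov(g_i,g_j)\ne0$ for some $j\ne i$.

\begin{lemma}\label{lem:match}
A read-$D$ forest with $v\ge14\ell^8\tau n$ correlated outputs is detectable.
\end{lemma}
\begin{proof}
Join two outputs if their covariance is nonzero, and take a maximal matching, with $s$ edges. The set $V$ of unmatched correlated outputs is pairwise uncorrelated, and each of its members has a matched neighbor. For a matched output $j$, Bessel's inequality gives
\[
\sum_{i\in V}\frac{\Cov(g_i,g_j)^2}{\Var g_i}\le\Var g_j\le\frac14.
\]
By Fact~\ref{fct:gran}, each nonzero term is at least $4/\ell^4$, so $j$ has at most $\ell^4/16$ neighbors in $V$. Hence $v\le2s(1+\ell^4/16)\le s\ell^4/4$.

The covariance of two bits changes by at most $3\delta$ between distributions at distance $\delta$. So each matched pair is $1/(3\ell^2)$-far from every product distribution. Since $s/(9\ell^4)\ge4v/(9\ell^8)\ge6\tau n$, Lemma~\ref{lem:test} applies.
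\end{proof}

\subsection{Rigid and Spread Forests}

\begin{lemma}\label{lem:spread}
Let $g$ be read-$D$, and suppose that $|g|\bmod r$ depends on more than $\tau n$ inputs.
\begin{enumerate}
\item[(a)] For every $k$, we have $\Pr[|g|=k]\le M^{-1/2}$.
\item[(b)] If $\|\alpha z\|\ge\beta\ge0$ for all integers $z\not\equiv0\pmod r$ with $|z|\le D$, then $|\E e^{2\pi\im\alpha|g|}|\le e^{-2\beta^2M}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For an input $j$, let $\Gamma(j)$ be the union of the sets $I(i)$ that contain $j$. It has at most $\ell D$ elements and meets at most $(\ell D)^2$ of the sets $\Gamma(j')$. Among the inputs on which $|g|\bmod r$ depends, greedily choose a set $T$ whose sets $\Gamma(j)$ are disjoint, with $|T|\ge\tau n/(\ell D)^2=\ell M$. No tree queries two inputs of $T$, so
\[
|g(x)|=\Delta_0+\sum_{j\in T}\Delta_jx_j,
\]
where the coefficients depend only on the inputs outside $T$. For $j\in T$, the coefficient $\Delta_j$ depends only on $\Gamma(j)$, so these coefficients are independent. They satisfy $|\Delta_j|\le D$, and $\Pr[\Delta_j\not\equiv0\ (\mathrm{mod}\ r)]\ge1/\ell$ by Fact~\ref{fct:gran}.

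The number $N$ of $j\in T$ with $\Delta_j\ne0$ dominates a binomial variable with parameters $|T|$ and $1/\ell$. Thus $\E[1/(N+1)]\le\ell/(|T|+1)$, and (a) follows from Fact~\ref{fct:lo} and Jensen's inequality. For (b), average over $x_T$ first and use $|1+e^{2\pi\im\alpha z}|/2\le1-2\|\alpha z\|^2$. This bounds the expectation by $(1-2\beta^2/\ell)^{|T|}$.
\end{proof}

Let $\Rcal$ be a set of moduli. We call $g$ \emph{rigid} if $|g|\bmod r$ is constant for some $r\in\Rcal$. We call it \emph{spread} if, for every $r\in\Rcal$, the function $|g|\bmod r$ depends on more than $\tau n$ inputs.

\begin{lemma}\label{lem:decomp}
Let $\Qcal$ be a distribution with $\eta\Qcal(y)\le\Ucal_\gamma^n(y)$ for all $y$. Suppose each read-$D$ forest that is rigid or spread either is detectable or lands in the support of $\Qcal$ with probability at most $p$. Then every forest $f$ satisfies
\[
\ov(f(\Ucal^m),\Qcal)\le p+(2/\eta)e^{-\tau n/D}.
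\]
\end{lemma}
\begin{proof}
At most $\ell n/D=\tau n$ inputs have degree above $D$. Fix them in all possible ways. If a resulting forest is not spread, then for some $r\in\Rcal$ its weight modulo $r$ depends on at most $\tau n$ inputs, and we fix those in all possible ways too. This writes $f(\Ucal^m)$ as a mixture of at most $4^{\tau n}$ read-$D$ forests, each rigid or spread.

Let $\Ecal$ be the union of the events of the detectable pieces and the complement of the support of $\Qcal$. Then $\Qcal(\Ecal)\le4^{\tau n}e^{-3\tau n}/\eta\le e^{-\tau n}/\eta$. Every piece, and hence $f$, misses $\Ecal$ with probability at most $p+e^{-\tau n/D}$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{A Single Hamming Slice}

Complementing the outputs if necessary, we assume $\gamma=k/n\le1/2$. Theorem~\ref{thm:lower} follows from three bounds, each for a different range of $k$.

\begin{proposition}\label{prop:dense}
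If $\gamma\ge1/(8\ell)$, then $\ov(f(\Ucal^m),\Dcal_k)\le\ell^{22}/\sqrt n+2(n+1)e^{-n/\ell^{27}}$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:decomp} with $\Rcal=\{0\}$ and $\tau=\ell^{-13}$. We may take $\eta=1/(n+1)$, because $k$ is the most likely weight under $\Ucal_\gamma^n$. By Lemma~\ref{lem:spread}(a), a spread forest has weight $k$ with probability at most $\ell^{22}/\sqrt n$.

It remains to show that a rigid read-$D$ forest $g$ is detectable. A constant output is $\gamma$-far from a bit of mean $\gamma$. If at least $n/2$ outputs are constant, Lemma~\ref{lem:test} applies, since $\gamma^2/2\ge1/(128\ell^2)\ge6\tau$. Otherwise, note that $\sum_j\Cov(g_i,g_j)=\Cov(g_i,|g|)=0$ for every $i$. So every non-constant output is correlated, and Lemma~\ref{lem:match} applies, since $14\ell^8\tau\le1/2$.
\end{proof}

\begin{proposition}\label{prop:sparse}
If $\gamma<1/(8\ell)$, then $\ov(f(\Ucal^m),\Dcal_k)\le2e^{-k/(16\ell^3)}$.
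\end{proposition}
\begin{proof}
Fix the at most $k/2$ inputs of degree above $2\ell n/k$ in all possible ways, and let $g$ be a resulting forest. If at least $n/2$ outputs of $g$ are identically zero, consider the event that these coordinates all vanish. It has probability $1$ under $g$ and at most $2^{-k}$ under $\Dcal_k$. Otherwise $\E|g|\ge n/(2\ell)\ge k+n/(4\ell)$ by Fact~\ref{fct:gran}, and Fact~\ref{fct:read} gives $\Pr[|g|=k]\le e^{-k/(16\ell^3)}$.

The union of the former events and the event $|y|\ne k$ has probability at most $2^{-k/2}$ under $\Dcal_k$. It is missed by $f$ with probability at most $e^{-k/(16\ell^3)}$.
\end{proof}

For very small $k$ we look at the position of the first one. The next proof is the decision list argument of Lovett, Wu, and Zhang \cite{LWZ21}, included for completeness.

\begin{proposition}\label{prop:tiny}
For every $k\ge1$, we have $\ov(f(\Ucal^m),\Dcal_k)\le9^d\gamma^{2/3}$.
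\end{proposition}
\begin{proof}
List the accepting leaves of the trees $1,\dots,n$, in this order, as subcubes $C_1,C_2,\dots$ of codimension at most $d$. Let $A_a=C_a\setminus\bigcup_{b<a}C_b$ have measure $p_a$. Draw $\rho$ as in Fact~\ref{fct:hyper} with $\beta=1/5$, and call $a$ \emph{alive} for $\rho$ if $A_a$ meets $\rho$. By Cauchy--Schwarz and Fact~\ref{fct:hyper}, we have $p_a^2\le\Pr[a\text{ is alive}]\cdot p_a^{5/3}$.

If $a$ is alive for $\rho$, then $a$ is the last index alive for $\rho'=\rho\cap C_a$. Thus $\rho'$ determines $a$, and $\rho$ is obtained from $\rho'$ by freeing some $j$ of the variables fixed by $C_a$. In that case $\Pr[\rho]=8^j\Pr[\rho']$. Summing over $\rho'$ gives
\[
\sum_ap_a^{1/3}\le\sum_a\Pr[a\text{ is alive}]\le\sum_j\binom dj8^j=9^d.
\]
Let $P_i$ be the probability that the first one of $f$ is in position $i$. This is the sum of $p_a$ over the leaves of tree $i$, so $\sum_iP_i^{1/3}\le9^d$. Under $\Dcal_k$ the same probability is at most $\gamma$. Overlap cannot decrease when a function is applied to both distributions, so it is at most $\sum_i\min\{P_i,\gamma\}\le9^d\gamma^{2/3}$.
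\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume $\ell^{27}\le\sqrt n$. If $\gamma\ge1/(8\ell)$, use Proposition~\ref{prop:dense}. If $k\le n^{1/4}$, Proposition~\ref{prop:tiny} gives $9^d/\sqrt n$. In the remaining case, Proposition~\ref{prop:sparse} gives $O(\ell^6/k^2)=O(\ell^6/\sqrt n)$.
\end{proof}

\subsection{Periodic Hamming Slices}

In the rest of this section $\gamma=1/2$. An output is \emph{biased} if its mean is not $1/2$. By Fact~\ref{fct:gran}, it is then $1/\ell$-far from a uniform bit.

\begin{lemma}\label{lem:odd}
Let $\tau\le\ell^{-13}$. If $g$ is read-$D$ and $|g|$ is constant modulo an odd $r\ge3$, then $g$ is detectable.
\end{lemma}
\begin{proof}
If at least $n/2$ outputs are biased, apply Lemma~\ref{lem:test}. Otherwise write $|g|=c+rh$ with $h$ integer-valued. An output $i$ that is neither biased nor correlated would satisfy
\[
1/4=\Cov(g_i,|g|)=r\Cov(g_i,h).
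\]
This is impossible, because $\Cov(g_i,h)$ is a dyadic rational. So at least $n/2$ outputs are correlated, and Lemma~\ref{lem:match} applies.
\end{proof}

\begin{lemma}\label{lem:four}
Let $t=\ell^{10}$ and $\tau\le4^{-t}$. If $g$ is read-$D$ and $|g|$ is constant modulo $4$, then $g$ is detectable.
\end{lemma}
\begin{proof}
Let $H$ be the set of inputs of degree above $\ell^9$, so that $|H|\le n/\ell^8\le n/(16\ell^4)$. Call an output $i$ \emph{balanced} if $\E[g_i\mid x_H]=1/2$ for all $x_H$.

Suppose first that at least $n/2$ outputs are not balanced. Let $\sigma_i(x_H)$ be the more likely value of $g_i$ given $x_H$, with ties broken towards $0$. It depends only on $I(i)\cap H$, and $\Pr[g_i=\sigma_i]\ge1/2$. For an unbalanced $i$, Fact~\ref{fct:gran} applied to $\ell\E[g_i\mid x_H]-\ell/2$ improves this to $1/2+\ell^{-2}$. Let $\Ecal$ be the set of strings that agree with some $\sigma(x_H)$ in at least $n/2+n/(4\ell^2)$ positions. By Fact~\ref{fct:read},
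\[
\Pr[g\notin\Ecal]\le e^{-n/(8\ell^4D)}
\quad\text{and}\quad
\Ucal^n(\Ecal)\le2^{|H|}e^{-n/(8\ell^4)}\le e^{-n/(16\ell^4)}.
\]
So $g$ is detectable.

Now suppose that at least $n/2$ outputs are balanced. For a balanced $i$, let $N(i)$ be the set of outputs $j$ such that $I(j)$ meets $I(i)\setminus H$. Then $i\in N(i)$ and $|N(i)|\le t$. Consider
\[
\psi(y)=(-1)^{y_i}\prod_{j\in N(i)}\im^{y_j}.
\]
Resampling the inputs in $I(i)\setminus H$ changes no output outside $N(i)$. Since $|g|\bmod4$ is constant, it does not change $\prod_{j\in N(i)}\im^{g_j}$ either. It does average $(-1)^{g_i}$ to zero, because $i$ is balanced. Hence $\E\psi(g)=0$. For uniform $y$ we have $|\E\psi(y)|=2^{-|N(i)|/2}$, so $g$ is $2^{-t/2-1}$-far from uniform on $N(i)$.

Each output lies in at most $t$ of the sets $N(i)$, so we can greedily select $n/(2t^2)$ disjoint ones. As $t\ge1024$, we have $2^{-t}/(8t^2)\ge6\cdot4^{-t}$, and Lemma~\ref{lem:test} applies.
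\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
Let $\Rcal$ consist of the divisors of $q$ that do not divide $q_0$. Take $\tau=\ell^{-13}$ in case (i) and $\tau=4^{-\ell^{10}}$ in case (ii). In both cases $\tau n/D\ge M\ge n/G$. Each $r\in\Rcal$ has an odd factor at least $3$ or, in case (ii) only, is divisible by $4$. So rigid read-$D$ forests are detectable by Lemmas~\ref{lem:odd} and~\ref{lem:four}.

Let $g$ be spread and read-$D$. Expand the indicator of $\Lambda$ in the characters $w\mapsto e^{2\pi\im aw/q}$, whose coefficients have modulus at most $1$. The characters of order dividing $q_0$ contribute the density of $\Lambda$ in the class of $w$ modulo $q_0$, which is at most $\theta(q_0)$. Every other character has order $r\in\Rcal$, and Lemma~\ref{lem:spread}(b) applies to it with $\beta=1/q$. Therefore
\[
\Pr[|g|\bmod q\in\Lambda]\le\theta(q_0)+qe^{-2M/q^2},
\]
and Lemma~\ref{lem:decomp} finishes the proof.
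\end{proof}

\subsection{The Middle Slice: The Leading Constant}

As in \cite{KOW25a,KOW25b}, we combine a bound on the probability of intervals with a comparison of nearby weights.

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
We may take $d=\lfloor\frac1{20}\log\log n\rfloor$. We apply Lemma~\ref{lem:decomp} with $\Rcal=\{3,4,5,\dots\}$, $\eta=1/(n+1)$, and $\tau=4^{-\ell^{10}}$. Then $D=n^{o(1)}$ is an integer and $M=n^{1-o(1)}$, so the last term of that lemma is negligible. Rigid forests are detectable by Lemmas~\ref{lem:odd} and~\ref{lem:four}.

Let $g$ be spread, read-$D$, and not detectable, and put $W=|g|$. By Lemmas~\ref{lem:test} and~\ref{lem:match}, all but $n/\ell$ outputs are neither biased nor correlated. Hence $\Var W\ge(1-o(1))n/4$.

Given a real $\alpha$, Dirichlet's theorem provides a reduced fraction $a/b$ with $b\le2D$ and $|\alpha-a/b|\le1/(2Db)$. Let $0<|z|\le D$. If $b\nmid z$, then $\|\alpha z\|\ge1/(2b)\ge1/(4D)$. If $b\mid z$ and $b\le2$, then $\|\alpha z\|\ge|\alpha-a/b|\ge\|2\alpha\|/2$. So Lemma~\ref{lem:spread}(b) applies with $r=\max\{b,3\}$ and $\beta=\|2\alpha\|/(2D)$. By Fourier inversion, every $w$ satisfies
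\[
|\Pr[W=w]-\Pr[W=w+2]|\le\int_0^12\pi\|2\alpha\|e^{-M\|2\alpha\|^2/(2D^2)}\,d\alpha=O(D^2/M)=n^{-1+o(1)}.
\]

Let $u=\lfloor n^{1/4}\rfloor$, and consider the $u$ weights $n/2,n/2+2,\dots,n/2+2(u-1)$. They lie in an interval of length $2u$. Fact~\ref{fct:clt} with $\Delta=\ell D$ gives
\[
u\bigl(\Pr[W=n/2]-un^{-1+o(1)}\bigr)\le\frac{2u}{\sqrt{2\pi\Var W}}+n^{-1/2+o(1)}.
\]
Thus $\Pr[W=n/2]\le(2+o(1))\sqrt{2/(\pi n)}=(2+o(1))\binom n{n/2}2^{-n}$, as required.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

\subsection{A Single Hamming Slice}

\paragraph{Packing Randomness into a Tree.}
For a countably supported distribution $P$, let $\kappa(P)=\sum_xP(x)^{0.9}$. This quantity is multiplicative on products and does not increase when atoms are merged. For a mixture, it is at most the sum of its values on the components. The next lemma starts from the binary expansions used by Knuth and Yao \cite{KY76}.

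\begin{lemma}\label{lem:pack}
For every $P$ and every integer $B\ge0$, there is a distribution $P'$ over functions $\phi$ on $\bin^B$ such that $\phi(z)\sim P$ for independent $\phi\sim P'$ and $z\sim\Ucal^B$, and
\[
\kappa(P')\le5+3\cdot2^{-B/10}\kappa(P).
\]
\end{lemma}
\begin{proof}
Cut each atom of $P$ into pieces according to the binary expansion of its mass, and let $n_j$ be the number of pieces of mass $2^{-j}$. Then $\sum_jn_j2^{-0.9j}\le\kappa(P)/(1-2^{-0.9})\le3\kappa(P)$.

For $j=0,1,2,\dots$, bundle the available pieces of mass $2^{-j}$ into groups of $2^B$. Cut each of the fewer than $2^B$ leftover pieces in half, and pass the halves to the next stage. The mass not yet bundled tends to zero. Each bundle defines a function $\phi$ that lists the atoms of its pieces, and we give $\phi$ the total mass of the bundle. Stage $j$ creates at most $n_j2^{-B}+2$ bundles, and none if $j<B$. Hence
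\[
\kappa(P')\le\sum_{j\ge B}(n_j2^{-B}+2)2^{0.9(B-j)}\le3\cdot2^{-B/10}\kappa(P)+5.\qedhere
\]
\end{proof}

A \emph{tree sampler} on a finite binary tree has uniform bits at each node. It computes the label of a node from the bits on the path from the root to that node.

\begin{lemma}\label{lem:tree}
Each of the following distributions can be produced within distance $\delta\le1/2$ by a tree sampler with $O(1)$ bits at every node other than the root.
\begin{enumerate}
\item[(a)] Independent labels whose distributions have $\kappa=O(1)$, using $O(\log(1/\delta))$ bits at the root.
\item[(b)] A uniform labeling of the leaves by bits with exactly $w$ ones, using $O(w+\log(1/\delta))$ bits at the root.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that a distribution has \emph{cost} at most $A$ if it is a mixture of tree samplers with $B$ bits per node, where the mixing distribution has $\kappa\le A$. Rounding the mixing weights down to multiples of $2^{-B'}$ loses mass at most $2^{-B'/10}A$. So $O(\log(A/\delta))$ extra bits at the root suffice to select the sampler with error $\delta$. We now bound the costs by induction on the tree.

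For (a), let each label have $\kappa\le A_0$. We show that the cost is at most $10$. The triple consisting of the root label and samplers for the two subtrees has $\kappa\le100A_0$. Apply Lemma~\ref{lem:pack} to this triple, with the bits of the root as $z$. Each $\phi$ is then a sampler for the whole tree. The cost is at most $5+300A_02^{-B/10}$, which is at most $10$ for a large constant $B$. A single node is handled in the same way.

For (b), take $B=100$. We show that the cost is at most $\Phi(w)=10\cdot4^w/(w+1)^2$. Note that $\Phi(w)\ge10$, and that a single leaf has cost $1$. Conditioned on their weights, the two subtrees are independent and uniform. So the pair of samplers for the subtrees has
\[
\kappa\le\sum_{w_1+w_2=w}\Phi(w_1)\Phi(w_2)\le100\cdot4^w\cdot\frac{4\pi^2/3}{(w+2)^2}\le132\,\Phi(w).
\]
By Lemma~\ref{lem:pack}, the cost is at most $5+396\,\Phi(w)/1024\le\Phi(w)$.
\end{proof}

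\paragraph{The Sampler.}
Put $T=C\log(n/\eps)$ for a large constant $C$. Call an integer $J\ge0$ \emph{admissible} for $k$ if $k/2^J\le8T$ and either $J=0$ or $k/2^J\ge T$. Every $k$ has an admissible $J$.

\begin{proposition}\label{prop:upper}
Let $k\le n/2$, and let $J$ be admissible for $k$. Then $\Dcal_k$ can be sampled within distance $\eps$ with locality $O(\log(n/\eps))$. The input positions read by each output depend only on $n$, $\eps$, and $J$.
\end{proposition}
\begin{proof}
Let $X_0=0,X_1,\dots,X_n=k$ be the prefix sums of a sample from $\Dcal_k$. Form the tree of intervals with root $[0,n]$ in which $[a,b]$ splits at $c=\lfloor(a+b)/2\rfloor$. The leaf $[i-1,i]$ stands for output $i$.

For a node $v=[a,b]$ put $\mu=k(b-a)/n$. At depth $j$, this is within $1$ of $k/2^j$. Call $v$ \emph{typical} if $|X_b-X_a-\mu|\le\mu/100$. By the Chernoff bound for sampling without replacement \cite{Hoe63}, all nodes of depth at most $J$ are typical except with probability $\eps/2$.

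\medskip\noindent\emph{Step 1: Approximating one split.}
Fix a node $v=[a,b]$ of depth $j<J$, and let $n_1=c-a$ and $n_2=b-c$. Given $X_a=u$ and $X_b=w$, the value $X_c=x$ has probability
\[
K(x\mid u,w)=\binom{n_1}{p_1}\binom{n_2}{p_2}\Big/\binom{n_1+n_2}{p_1+p_2},
\qquad\text{where }p_1=x-u,\ p_2=w-x.
\]
We set $K=0$ for impossible arguments. Let $s=s_j=\lfloor\frac12\log(k/2^j)\rfloor$, so that $2^s=\Theta(\sqrt\mu)$. For $r\ge1$, two integers lie in the same \emph{$r$-cell} if they agree except possibly in their lowest $\max\{s-r,0\}$ binary digits.

Define $K_r(x\mid u,w)$ by minimizing $K$ as its three arguments range over their $r$-cells, and then rounding down to a multiple of $2^{-s-2r}$. Put $K_0=0$. Then $K_r$ depends only on the $r$-cells of its arguments, and it increases to $K$ as $r\to\infty$.

\begin{claim}\label{clm:smooth}
There is a universal integer $r_0\ge1$ such that $\sum_xK_r(x\mid u,w)\ge1-2^{r_0-r}$ for all $r\ge1$ whenever $v$ is typical.
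\end{claim}
\begin{proof}
Let $Z=p_1-p_2$. Since $|n_1-n_2|\le1$, we have $\E Z^2=O(\mu)$ under $K$. Increasing $p_1$ by one, with $p_2$ fixed, multiplies $K$ by
\[
\Bigl(1-\frac{Z+1}{2(p_1+1)}\Bigr)\Big/\Bigl(1+\frac{n_2-n_1+Z}{2(n_1-p_1)}\Bigr).
\]
Since $k\le n/2$, we have $n_1,n_2\ge\mu-1/2$. So this factor is $\exp(\pm O((|Z|+1)/\mu))$ when $p_1,p_2\in[0.4\mu,0.6\mu]$. The same holds for $p_2$.

If $r\ge s$, the minimization has no effect. Otherwise, moving within the cells changes $p_1$ and $p_2$ by at most $2h$, where $h=2^{s-r}=O(\sqrt\mu)$. When $|Z|\le\mu/10$, both stay in $[0.4\mu,0.6\mu]$, so the minimum is at least $(1-O(h(|Z|+h)/\mu))K$. The minimization therefore loses total mass
\[
O(h/\sqrt\mu)+\Pr[|Z|>\mu/10]=O(2^{-r})+O(1/\mu)=O(2^{-r}).
\]
The rounding loses at most $2^{-s-2r}$ at each of the $O(2^{s+r})$ points with $|Z|\le2^{s+r}$. The other points have total mass $O(4^{-r})$ by Chebyshev's inequality.
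\end{proof}

\noindent\emph{Step 2: An exact lazy process.}
Given $u$ and $w$, divide $[0,1)$ into consecutive half-open intervals indexed by pairs $(r,Q)$, where $Q$ is an $r$-cell. They are ordered first by $r$ and then by $Q$, and the interval of $(r,Q)$ has length $\sum_{x\in Q}(K_r-K_{r-1})(x\mid u,w)$. This length is a multiple of $2^{-3r}$.

Draw a uniform $\lambda_v\in[0,1)$ and a uniform $s$-digit integer $\xi_c$. Select the pair $(r,Q)$ whose interval contains $\lambda_v$, and let $X_c$ be the element of $Q$ whose lowest $\max\{s-r,0\}$ digits agree with $\xi_c$. Since $K_r-K_{r-1}$ is constant on $Q$, the value $X_c$ has law exactly $K(\cdot\mid u,w)$.

Let $e_v$ be the position of the first zero in the binary expansion of $\lambda_v$, and put $R_v=e_v+r_0$. Then $\lambda_v<1-2^{r_0-R_v}$. If $v$ is typical, Claim~\ref{clm:smooth} shows that the selected pair has $r\le R_v$. The pair is thus determined by the first $3R_v$ digits of $\lambda_v$ and the $R_v$-cells of $X_a$ and $X_b$.

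Let the \emph{label} of $v$ consist of these $3R_v$ digits and two uniform strings of length $R_v$, one for each endpoint of $v$. There are $2^{5R_v-e_v}$ labels with a given value of $e_v$, each of probability $2^{-5R_v}$. So the label has $\kappa=\sum_{e\ge1}2^{(e+r_0)/2-e}=O(1)$.

We take the digits of $\xi_c$ from the labels. If $c$ is the midpoint of a node of depth $j$, then at each depth $j+1,\dots,J-1$ exactly two nodes have $c$ as an endpoint. Concatenate their strings for $c$, in order of depth and from left to right, and append $s_j$ uniform bits private to $c$. The first $s_j$ bits of the result are the digits of $\xi_c$, starting from the most significant. Conditioned on all the $\lambda_v$, the $\xi_c$ are independent and uniform. So the process samples the prefix sums at the endpoints of the depth-$J$ nodes exactly.

\medskip\noindent\emph{Step 3: Reading the process locally.}
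Assume all nodes of depth at most $J$ are typical. Give output $i$ the labels of its ancestors of depth less than $J$, and of their left and right neighbors at the same depth. We show by induction on $j<J$ that it can find the pair selected at its ancestor $v$ of depth $j$.

Let $a\notin\{0,n\}$ be an endpoint of $v$. Then $a$ is the midpoint of an ancestor of depth $j'<j$, whose selected cell is known. Every node of depth $j'+1,\dots,j$ with endpoint $a$ is an ancestor of $i$ or a neighbor of one. Their labels supply at least $j-j'+R_v\ge s_{j'}-s_j+R_v$ leading digits of $\xi_a$, or else all of its digits. This determines the $R_v$-cell of $X_a$ at depth $j$, and completes the induction.

Now let $[a,b]$ be the ancestor of $i$ at depth $J$. If output $i$ also reads the $O(\log n)$ private bits of $a$ and $b$, it learns $X_a$ and $X_b$ exactly, and $X_b-X_a\le9T$. We fill each such interval by Lemma~\ref{lem:tree}(b) with error $\eps/(4n)$. Each interval has its own input bits, and uses the same ones whatever its weight. This costs each output $O(T)$ bits.

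Finally, we generate the labels by Lemma~\ref{lem:tree}(a) with error $\eps/4$. The labels given to output $i$ then depend only on the bits at three root paths per level, all of which consist of its ancestors and their neighbors. This is $O(\log(n/\eps))$ bits in total. An output that cannot complete the procedure returns $0$. The total error is at most $\eps/2+\eps/4+\eps/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For an allowed weight $k$, write $k'=\min\{k,n-k\}$, and let $k^*$ be the largest such value. If $k^*\le8T$, then $J=0$ is admissible for every $k'$. Otherwise choose $J$ with $4T<k^*/2^J\le8T$, which is admissible for every $k'\ge k^*/4$. Consecutive binomial coefficients below $k^*/2$ grow by a factor of at least $2$. So the weights with $k'<k^*/4$ have total probability at most $(n+1)2^{-k^*/4}\le\eps$.

Sample the weight with error $\eps$ from $O(\log(n/\eps))$ bits read by all outputs. Then apply Proposition~\ref{prop:upper} to $k'$ with this $J$, and complement the string if $k\ne k'$. The error is at most $3\eps$, and we rescale $\eps$.
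\end{proof}

\subsection{Periodic Hamming Slices}

We now prove Theorem~\ref{thm:two}. Constants may depend on $q$. Let $N=2^L$ be the power of two in $[4\log n,8\log n)$. Both samplers use a random integer vector $\xi\in[-Z,Z]^t$, with $t,Z=n^{o(1)}$, such that
\begin{equation}\label{eq:moments}
\E\prod_{i\in S}\xi_i=0\qquad\text{whenever }0<|S|<N.
\end{equation}

\paragraph{The Common Framework.}
Let $B=\lceil C\log(tZ)\rceil$ for a large constant $C$. Divide the outputs into \emph{sites} of between $B$ and $2B$ bits, grouped into \emph{blocks} of $t$ sites.

On a site with $b$ bits, the probability of each residue of the weight differs from $1/q$ by $2^{-\Omega(B)}$. Because $q$ is a power of two, the difference is a multiple of $2^{-b}$. Spread the correction for each residue as evenly as possible over its class, in units of $2^{-2b}$. This gives a signed measure $\nu$ of total mass zero, with $|\nu(y)|\le2^{-b}/(2tZ)$, such that $\Ucal^b+\nu$ has an exactly uniform residue. For integers $|z|\le Z$, the distribution $\mu_z=\Ucal^b+z\nu$ can be sampled exactly from $4B$ bits. So can $\mu_1$ conditioned on any residue.

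Give each block an independent copy of $\xi$, and let $\Pi=\E_\xi\bigotimes_i\mu_{\xi_i}$. Expand this product within one block. By \eqref{eq:moments}, the terms with $s$ factors $\nu$ vanish for $0<s<N$. For larger $s$, they have total $\ell_1$ norm at most $t^sZ^s(2tZ)^{-s}=2^{-s}$. Hence $\|\Pi-\Ucal^n\|_1\le n2^{1-N}\le2n^{-3}$.

Each construction calls some sites \emph{absorbing}, and guarantees that there is at least one and that they have $\xi_i=1$. The other sites are \emph{free}. A free site outputs $y_i\sim\mu_{\xi_i}$. The absorbing sites receive residues that are uniform subject to the total weight being $c$ modulo $q$, and each outputs a sample of $\mu_1$ conditioned on its residue.

Under $\bigotimes_i\mu_{\xi_i}$, the total weight is $c$ modulo $q$ with probability exactly $1/q$. So the output law is $q\Pi$ restricted to this event, which is within $O(n^{-3})$ of $\Dcal_{q,\{c\}}$. It remains to construct $\xi$ and to route the residues of the free sites to absorbing sites.

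We will use that elements of $\Zbb/q\Zbb$ that are uniform subject to having sum $z$ can be generated as consecutive differences of a sequence $0,\phi_1,\phi_2,\dots,z$ with independent uniform $\phi_a$.

\paragraph{The Adaptive Sampler.}
Take $t=N^4$, and arrange a block into $N^3$ rows of $N$ sites. In each row, let $x_0=0$ and $x_N=1$, and draw uniform bits $x_1,\dots,x_{N-1}$. Give the $i$-th site the sign $\chi_i=1$ if $x_{i-1}\ne x_i$, and $\chi_i=-1$ otherwise. Any $N-1$ signs are independent and uniform. Binary search finds a site with $\chi_i=1$ in $L$ probes, and we call it the \emph{representative} of the row.

Fix six partitions of the block, each into $N^3$ possibly empty groups, such that every non-empty set of fewer than $N$ sites meets some group in exactly one site. Random partitions have this property. Indeed, if one of them isolates no element of a set of size $s<N$, then at least $s/2$ elements fall into the group of an earlier element. This has probability at most $2^s(s/N^3)^{s/2}\le(2/N)^s$, and $\sum_{s\ge1}N^{4s}(2/N)^{6s}<1$ for large $n$.

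Each group $G$ picks a uniform site of the block, and \emph{hits} it if the site lies in $G$. Let $\alpha_i=(1-t)^{h_i}$, where $h_i\le6$ is the number of groups hitting $i$. For $0<|S|<N$,
\[
\E\prod_{i\in S}\alpha_i=\prod_G(1-|S\cap G|)=0.
\]
Put $\xi_i=\chi_i+(1-\chi_i)\alpha_i$. Then $\E[\prod_{i\in S}\xi_i\mid\chi]=\prod_{i\in S}\chi_i$ for $|S|<N$, which gives \eqref{eq:moments}. We may take $Z=3t^6$, so $B=O(L)$.

A site is free if it is hit and has $\chi_i=-1$. All other sites, including the representatives, have $\xi_i=1$ and are absorbing. If the first group that hits a free site is the $a$-th group of its partition, assign that site to the representative of row $a$.

Generate residues $z_i$ for all sites, uniform subject to having sum $c$. An absorbing site $j$ takes the residue $z_j+\sum_i(z_i-|y_i|)$, where $i$ ranges over the free sites assigned to $j$. These residues have the required law. With $O(L)$ probes, a site can decide its role, find the at most six sites assigned to it, and compute their strings. So the depth is $O(\log\log n)$.

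\paragraph{The Non-Adaptive Sampler.}
Let $\Sigma=\bin\times\bin^L$ and $A=|\Sigma|$. Identify a block with the leaves $\Sigma^L$ of the $A$-ary tree of height $L$, so that $t=A^L$.

We define random vectors $\xi^{(h)}$ indexed by $\Sigma^h$, starting from $\xi^{(0)}=1$. To obtain $\xi^{(h+1)}$, \emph{mark} a uniform child of the root and give every child an independent copy of $\xi^{(h)}$. Then multiply the copy of the marked child coordinatewise by
\[
\zeta=\bigl(0,\dots,0,\ (1-A)A^h-p+1,\ 1,\dots,1\bigr),
\]
where the exceptional entry is in a uniform position $p\in\{1,\dots,A^h\}$. Considering the least element of $S$ shows that $\E\prod_{i\in S}\zeta_i=1-A$ for every non-empty $S$.

We claim that $\E\prod_{i\in S}\xi^{(h+1)}_i=0$ for $0<|S|<2^{h+1}$. If $S$ lies below one child, the expectation has the factor $\frac{A-1}A+\frac{1-A}A=0$. Otherwise some child has between $1$ and $2^h-1$ elements of $S$ below it, and the claim follows by induction. Thus $\xi=\xi^{(L)}$ satisfies \eqref{eq:moments} with $Z=t^L$, and $B=O(L^3)$. Each coordinate of $\xi$ is a function of $O(L^3)$ fixed input bits.

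A site is absorbing if its path from the root avoids all marked children, in which case $\xi_i=1$. Each internal node $v$ uses its own input bits to generate $\zeta$, the copy of $\xi^{(h)}$, and the strings $y_{v,u}$ for all positions $u\in\Sigma^h$ below its marked child. Each $y_{v,u}$ is a function of $O(L^3)$ fixed bits. A free site whose path first enters a marked child at $v$, and then follows $u=((\beta_1,w_1),\dots,(\beta_h,w_h))$, outputs $y_{v,u}$. We assign it to the absorbing site
\[
\bigl(v,\ (*,\beta_1\cdots\beta_h0\cdots0),\ (*,w_1),\dots,(*,w_h)\bigr),
\]
where each $*$, from left to right, is the least bit that avoids the marked child.

For a site $j$ and an ancestor $v$, the address of $j$ determines the only $u$ that could be assigned to $j$ from $v$. The marks along the path of $j$ determine whether it is. So each site reads at most $2L$ fixed strings $y_{v,u}$.

It remains to generate residues $z_j$ for the absorbing sites, uniform subject to having sum $c$. Split $c$ among the blocks by consecutive differences. Then split the value of each node among its $A-1$ unmarked children in the same way. The $a$-th child has rank $a$ or $a-1$ among the unmarked children, so it reads at most three fixed terms of the sequence. An absorbing site $j$ takes the residue $z_j-\sum_i|y_i|$, where $i$ ranges over the sites assigned to it. The locality is $O(L^4)$, which completes the proof of Theorem~\ref{thm:two}.\qed

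\end{document}
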